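\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathrm{Teich}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Cv}{\mathcal{C}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\dvol}{\,d\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{$L^p$ stretch lines for hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
William Thurston suspected that his Lipschitz distance on Teichm\"uller space belongs to a theory of $L^p$ comparisons. We construct such a theory. For $2<p<\infty$, we prove that between two marked closed hyperbolic surfaces there is a unique homeomorphism minimizing the supremum of $|Df|^p/J_f$. It is affine in coordinates given by a $p$-harmonic measured foliation and its conjugate, and its distortion is computed by ratios of $p$-extremal lengths of simple closed curves. The resulting distance is Finsler and uniquely geodesic. It converges to Teichm\"uller's distance as $p\to2$ and to Thurston's distance as $p\to\infty$. For compact surfaces with boundary, the limit as $p\to\infty$ is the arc distance.
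\end{abstract}

\maketitle

\section{Introduction}

This paper joins Teichm\"uller's distance to Thurston's distance by a continuous family of distances $d_p$ on Teichm\"uller space. We show that Teichm\"uller's existence and uniqueness theorems and Kerckhoff's formula hold for every finite $p\ge2$.

\subsection{The theories of Teichm\"uller and Thurston}
Teichm\"uller's distance measures the least quasiconformal dilatation of a homeomorphism between two marked surfaces. The extremal map is unique, it is affine in the coordinates of a quadratic differential, and any two points lie on a unique geodesic (see Bers \cite{Bers}). Kerckhoff \cite{Ke} computed this distance by ratios of extremal lengths of simple closed curves.

Thurston \cite{Th} replaced the dilatation by the Lipschitz constant. He proved that the resulting distance is computed by ratios of hyperbolic lengths, and he built geodesics for it, the \emph{stretch lines}. In his theory neither extremal maps nor geodesics are unique. In the abstract of the 1998 version of his paper he asks for a proof based on more general principles, and adds: ``I also suspect that this theory fits into a context including $L^p$ comparisons''.

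\subsection{Later developments}
Alessandrini-Disarlo \cite{AD} constructed stretch lines for surfaces with boundary, where Thurston's distance is replaced by the \emph{arc distance} $d_A$ of Liu-Papadopoulos-Su-Th\'eret \cite{LPST}. Doubling does not suffice for this, because Thurston's maps need not respect the symmetry of the double. Pan-Wolf \cite{PW} showed that harmonic map rays and their duals degenerate to Thurston and Teichm\"uller geodesics respectively. They used this to select a canonical Thurston geodesic between two points, and to prove, for compact surfaces, the conjecture of \cite{AD} that $d_A$ is the Lipschitz distance defined by homeomorphisms.

Several $L^p$ theories are close to ours. Daskalopoulos-Uhlenbeck \cite{DU1,DU2} obtain best Lipschitz maps as limits of minimizers of $p$-energies. In \cite{DU1} they consider a $p$-harmonic map from a hyperbolic surface to the circle, its conjugate, and the flat structure defined by the pair; these are the orientable examples of the structures used below. Dylan Thurston \cite{DT} interpolates between extremal length and Lipschitz comparisons for maps between \emph{graphs}. Martin-Yao \cite{MY} solve a different problem, the minimization of the $L^p$ norm of the conformal distortion. To our knowledge, the extremal problem below has not been solved before for any $2<p<\infty$.

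\subsection{Our results}
Let $S$ be a closed oriented surface of genus at least two, let $2<p<\infty$, and let $X,Y\in\T(S)$ be hyperbolic structures. Let $\mathcal H(X,Y)$ be the set of Lipschitz homeomorphisms $X\to Y$ homotopic to the identity. The \emph{$p$-distortion} of $f\in\mathcal H(X,Y)$ is
\[K_p(f)=\inf\{K \mid |Df|^p\le K J_f \text{ almost everywhere}\},\]
where $|Df|$ is the operator norm and $J_f$ is the Jacobian. This quantity is familiar from composition operators on Sobolev spaces \cite{GGR}. Let $\Cv$ be the set of homotopy classes of essential simple closed curves. The \emph{$p$-extremal length} of $\gamma\in\Cv$, a power of Fuglede's modulus \cite{Fu}, is
\[\ell_{p,X}(\gamma)=\sup_{\|\rho\|_{L^p(X)}\le1}L_\rho(\gamma),\qquad L_\rho(\gamma)=\inf_{c\in\gamma}\int_c\rho\,ds,\]
where $\rho\ge0$ is Borel and $c$ is rectifiable. We set
\[d_p(X,Y)=\inf_{f\in\mathcal H(X,Y)}\frac1p\log K_p(f),\qquad D_p(X,Y)=\sup_{\gamma\in\Cv}\log\frac{\ell_{p,Y}(\gamma)}{\ell_{p,X}(\gamma)}.\]
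For $p=2$ both formulas give Teichm\"uller's distance $d_2$.

Let $\Q^1(S)$ be the space of unit area quadratic differentials. If $\phi\in\Q^1(S)$ has natural coordinates $(u,v)$, let $\phi_t$ be the differential with natural coordinates $(e^tu,e^{-t}v)$. A hyperbolic metric on $S$ is \emph{$p$-adapted} to $\phi$ if, away from the zeros, it has the form
\[a^2du^2+a^{2(p-1)}dv^2,\]
with $a\to\infty$ at the zeros (see Definition \ref{def:adapted}). This says that $dv=|du|^{p-2}{*du}$, so that $u$ is $p$-harmonic and $v$ is its conjugate in the sense of Aronsson-Lindqvist \cite{AL}.

\begin{theorem}\label{thm:stretch}
For every $\phi\in\Q^1(S)$ there is a unique hyperbolic metric $p$-adapted to $\phi$. Let $\pi_p(\phi)\in\T(S)$ be its class, and put $X_\phi^t=\pi_p(\phi_t)$. For $t>0$ the identity of $S$ defines a homeomorphism $\Phi^t:X_\phi^0\to X_\phi^t$, called the \emph{$p$-stretch map}, such that:
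\begin{enumerate}
\item away from the zeros of $\phi$, the map $\Phi^t$ is a diffeomorphism, its only direction of maximal stretch is the horizontal one, and $|D\Phi^t|^p=e^{pt}J_{\Phi^t}$;
\item $\Lip(\Phi^t)\le e^{pt/(p-2)}$;
\item every other $f\in\mathcal H(X^0_\phi,X^t_\phi)$ has $K_p(f)>e^{pt}$;
\item $d_p(X^0_\phi,X^t_\phi)=D_p(X^0_\phi,X^t_\phi)=t$.
\end{enumerate}
\end{theorem}

Applying (4) to $\phi_s$, we see that the \emph{$p$-stretch line} $\R\ni t\mapsto X^t_\phi$ is a unit speed geodesic. Our main result is that these lines join all pairs of points.

\begin{theorem}\label{thm:main}
The map $(\phi,t)\mapsto(X^0_\phi,X^t_\phi)$ is a homeomorphism from $\Q^1(S)\times\R_{>0}$ onto the set of pairs of distinct points of $\T(S)$. Hence for all $X\ne Y$ there is a unique $f\in\mathcal H(X,Y)$ of least $p$-distortion. It is a $p$-stretch map, and
\[K_p(f)^{1/p}=\sup_{\gamma\in\Cv}\frac{\ell_{p,Y}(\gamma)}{\ell_{p,X}(\gamma)}.\]
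\end{theorem}

Distances and Finsler metrics are not required to be symmetric.

\begin{corollary}\label{cor:geodesic}
The function $d_p=D_p$ is a distance induced by a Finsler metric. There is exactly one geodesic segment from any point to any other, and it is part of a unique $p$-stretch line.
\end{corollary}

In particular the geodesic flow of $d_p$ is conjugate to the Teichm\"uller flow, equivariantly for the mapping class group. Next we identify the two ends of the family. Let $d_{Th}$ be Thurston's curve distance and $d_{Lh}$ his Lipschitz distance (see Section \ref{sec:background}).

\begin{theorem}\label{thm:limits}
\begin{enumerate}
\item For all $X,Y$, the function $p\mapsto d_p(X,Y)$ is continuous on $[2,\infty)$.
\item As $p\to\infty$, $d_p$ converges locally uniformly to $d_{Th}$, and $d_{Th}=d_{Lh}$.
\item Let $\phi\in\Q^1(S)$ have horizontal measured lamination $\lambda$. Every sequence $p_j\to\infty$ has a subsequence along which the $p$-stretch lines of $\phi$ converge to a geodesic $t\mapsto X^t$ of $d_{Th}$ with $\ell_{X^t}(\lambda)=e^t$. If the support of $\lambda$ is maximal, the limit is one of Thurston's stretch lines.
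\end{enumerate}
\end{theorem}

The equality $d_{Th}=d_{Lh}$ is Thurston's theorem; the proof obtained here does not use laminations. Since our extremal maps are unique, they respect symmetries, and surfaces with boundary can be treated by doubling.

\begin{corollary}\label{cor:boundary}
Let $S'$ be a compact oriented surface with non-empty boundary and $\chi(S')<0$. Between distinct points of $\T(S')$ there is a unique homeomorphism of least $p$-distortion. The distance $d_p$ on $\T(S')$ is Finsler and uniquely geodesic, and it converges to $d_A$ as $p\to\infty$.
\end{corollary}

The proof also recovers the equality $d_A=d_{Lh}$ of \cite{PW}.

\subsection{Sketch of the proof of Theorem \ref{thm:stretch}}
The function $\psi=\log a$ of an adapted hyperbolic metric solves an equation
\[A(\psi)_{uu}+B(\psi)_{vv}=e^{p\psi},\]
with $A$ and $B$ increasing. It degenerates at the zeros of $\phi$. We solve it by approximating it with equations that agree with Liouville's equation near the zeros. The limit is controlled by the quasiregularity of the complex gradient of $u$.

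The horizontal and vertical stretch factors $s_1,s_2$ of $\Phi^t$ satisfy $s_1^{p-1}/s_2=e^{pt}$ by construction. This computes $K_p(\Phi^t)$ only if $s_1\ge s_2$ everywhere. For $p=2$ the inequality is automatic. For $p>2$ it is the main point, and it depends on negative curvature: a suitable multiple of the metric of $X^0_\phi$ is adapted to $\phi_t$, and we compare it with the metric of $X^t_\phi$ by an anisotropic version of the Ahlfors-Schwarz lemma \cite{Ah}. The rest follows the classical pattern \cite{Bers}: a length-area argument gives unique extremality, and invariance of domain then gives Theorem \ref{thm:main}.

\subsection{Open problems}
We do not treat surfaces with cusps. We also expect that subsequences are unnecessary when $p\to\infty$.

\begin{conjecture}
For all $X,Y\in\T(S)$, the $d_p$-geodesic from $X$ to $Y$ converges as $p\to\infty$.
\end{conjecture}

It would be interesting to compare the limit with the geodesic selected in \cite{PW}.

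\subsection{Organization of the paper}
Section \ref{sec:background} collects elementary properties of $d_p$ and $D_p$ and some facts on quadratic differentials. In Section \ref{sec:adapted} we prove local estimates and compactness for adapted metrics. Section \ref{sec:schwarz} contains the Schwarz lemma. Theorem \ref{thm:stretch} is proved in Section \ref{sec:stretch}, and the other results in Section \ref{sec:geometry}.

\section{Background}\label{sec:background}

We use standard elliptic theory as in \cite{GT}, and standard facts on quasiconformal maps as in \cite{AIM}. We write $x\asymp y$ if $x/y$ is bounded above and below by positive constants.

\subsection{Four functionals}
Let $\ell_X$ denote hyperbolic length. Thurston's functionals are
\[d_{Th}(X,Y)=\sup_{\gamma\in\Cv}\log\frac{\ell_Y(\gamma)}{\ell_X(\gamma)},\qquad d_{Lh}(X,Y)=\inf_{f\in\mathcal H(X,Y)}\log\Lip(f).\]
Since $X$ and $Y$ have equal area, $d_{Lh}\ge0$. Since $J_f\le|Df|^2$, we have $\Lip(f)^{p-2}\le K_p(f)$. Therefore
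\begin{equation}\label{eq:lip}
d_{Th}\le d_{Lh}\le\frac{p}{p-2}\,d_p .
\end{equation}

\begin{lemma}\label{lem:length}
Let $r$ be the injectivity radius of $X$ and let $0<\epsilon\le r/2$. For every $\gamma\in\Cv$,
\[\Area(X)^{-1/p}\le\frac{\ell_{p,X}(\gamma)}{\ell_X(\gamma)}\le\frac{\sinh\epsilon}{\epsilon}\,(2r\sinh\epsilon)^{-1/p}.\]
In particular this ratio tends to $1$ as $p\to\infty$, uniformly in $\gamma$ and locally uniformly in $X$.
\end{lemma}
\begin{proof}
For the lower bound take $\rho$ constant. For the upper bound, put $\ell=\ell_X(\gamma)$ and let $N$ be the $\epsilon$-neighborhood of the closed geodesic in the annular cover associated with $\gamma$. Its area is $2\ell\sinh\epsilon$. Distinct lifts to $N$ of a point of $X$ are at least $2r$ apart, so their projections to the geodesic are at least $r$ apart. Thus there are at most $\ell/r$ of them. Integrating over the equidistant curves in $N$ and using H\"older's inequality,
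\[2\epsilon L_\rho(\gamma)\le\int_N\rho\dvol\le(\ell/r)^{1/p}\,\|\rho\|_{L^p(X)}\,(2\ell\sinh\epsilon)^{1-1/p}.\qedhere\]
\end{proof}

\begin{lemma}\label{lem:basic}
We have $K_p(f_2\circ f_1)\le K_p(f_2)K_p(f_1)$ and $D_p\le d_p$. The functionals $d_p$ and $D_p$ satisfy the triangle inequality and are continuous.
\end{lemma}
\begin{proof}
Assume both distortions are finite. Let $E$ be the null set where $f_2$ is not differentiable or violates its distortion inequality. By the area formula, $J_{f_1}=0$ almost everywhere on $f_1^{-1}(E)$. Hence $Df_1$ and $D(f_2\circ f_1)$ vanish almost everywhere there. Elsewhere the chain rule gives the first inequality.

Given $f\in\mathcal H(X,Y)$ and $\rho$ on $Y$, let $\rho'=(\rho\circ f)\operatorname{lip}f$. Here $\operatorname{lip}f$ is the pointwise Lipschitz constant, which equals $|Df|$ almost everywhere. Then $L_{\rho'}(\gamma)\ge L_\rho(\gamma)$, and the area formula gives
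\begin{equation}\label{eq:pullback}
\int_X(\rho\circ f)^p|Df|^p\dvol\le K_p(f)\int_Y\rho^p\dvol .
\end{equation}
Thus $D_p\le d_p$. The triangle inequalities are now clear. They imply continuity, because nearby points of $\T(S)$ are related by almost isometric diffeomorphisms.
\end{proof}

\subsection{Flat structures}
A \emph{flat structure} $\phi$ is a complex structure on the oriented topological surface $S$ with a non-zero holomorphic quadratic differential. We denote its set of zeros by $\Sigma$. On $S\setminus\Sigma$ there are \emph{natural coordinates} $w=u+iv$ with $\phi=dw^2$, unique up to $w\mapsto\pm w+c$. At a zero of order $n-2$ the metric $|dw|^2$ has cone angle $n\pi$, and the horizontal line field has index $1-n/2$.

The space $\Q(S)$ of flat structures up to isotopy is the complement of the zero section in a vector bundle over $\T(S)$, and $\dim\Q(S)=2\dim\T(S)$. Put $i(\gamma,|du|)=\inf_{c\in\gamma}\int_c|du|$, and similarly for $|dv|$. We need three classical facts.
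\begin{itemize}
\item[(F1)] $\phi_j\to\phi$ in $\Q(S)$ if and only if $i(\gamma,|du_j|)\to i(\gamma,|du|)$ and $i(\gamma,|dv_j|)\to i(\gamma,|dv|)$ for all $\gamma\in\Cv$ (Gardiner-Masur \cite{GM}, together with invariance of domain).
\item[(F2)] A flat geodesic, closed or with fixed endpoints, minimizes both $\int|du|$ and $\int|dv|$ in its homotopy class (Strebel \cite[\S24]{St}).
\item[(F3)] Flat structures consisting of a single horizontal cylinder are dense (Masur \cite{Ma}).
\end{itemize}

\section{Adapted metrics}\label{sec:adapted}

\subsection{The curvature equation}
For the approximation argument we need more general functions than $a^{p-1}$. A \emph{profile} is a smooth function $\beta:\R_{>0}\to\R_{>0}$ such that, for some constant $P$,
\[1\le m(a):=a\beta'(a)/\beta(a)\le P .\]
We write $\beta_j\to\beta$ for smooth convergence on compact sets, with a common $P$.

\begin{definition}[Adapted metric]\label{def:adapted}
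A metric $g$ on $S\setminus\Sigma$ is \emph{$\beta$-adapted} to $\phi$ if:
\begin{enumerate}
\item $g=a^2du^2+b^2dv^2$ and $b=\beta(a)$, where $a$ is a smooth positive function tending to $\infty$ at $\Sigma$;
\item there is a homeomorphism from $S$ to a closed surface of constant curvature $-\kappa<0$ which is a Riemannian isometry on $(S\setminus\Sigma,g)$.
\end{enumerate}
It is \emph{hyperbolic} if $\kappa=1$, and \emph{$p$-adapted} if $\beta(a)=a^{p-1}$.
\end{definition}

We identify $S$ with the surface in (2). The smooth structures given by $g$ and by $\phi$ agree away from $\Sigma$, but may differ at $\Sigma$. Norms are taken with respect to $g$, so
\[|du|=1/a,\qquad|dv|=1/b,\qquad dv=(a/b)\,{*du},\qquad d\mathrm{vol}=ab\,du\,dv.\]
In the $p$-adapted case $|du|^p\dvol=du\,dv$, so $\|du\|_{L^p}=1$ if $\phi$ has unit area.

Put $\psi=\log a$, and choose functions $A,B$ with $A'(\psi)=\beta'(a)$ and $B'(\psi)=a/\beta(a)$. In the $p$-adapted case we take
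\begin{equation}\label{eq:AB}
A=\frac{p-1}{p-2}\,a^{p-2},\qquad B=-\frac1{p-2}\,a^{2-p}.
\end{equation}
The connection form of the coframe $(a\,du,b\,dv)$ is
\begin{equation}\label{eq:omega}
\omega=-\frac{a_v}{b}\,du+\frac{b_u}{a}\,dv=-B(\psi)_v\,du+A(\psi)_u\,dv .
\end{equation}
Hence the curvature equation $d\omega=\kappa\dvol$ reads
\begin{equation}\label{eq:curv}
A(\psi)_{uu}+B(\psi)_{vv}=\kappa\,ab .
\end{equation}
Let $z$ be an isothermal coordinate, $g=e^{2\sigma}|dz|^2$, and let $\theta$ be the argument of the horizontal direction. Then $\omega=d\theta+{*d\sigma}$. So for a small disc $D$ with smooth boundary around a zero of order $n-2$,
\begin{equation}\label{eq:GB}
\int_{\partial D}\omega=(2-n)\pi+\kappa\,\Area_g(D).
\end{equation}

\subsection{The complex gradient}
The next lemma is a version of the quasiregularity of the gradient of a $p$-harmonic function, due to Bojarski-Iwaniec \cite{BI} in the plane; see G.~Alessandrini-Sigalotti \cite{AS} for variable coefficients.

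\begin{lemma}\label{lem:qr}
Let $g$ be $\beta$-adapted, and let $z$ be an isothermal coordinate with values in the unit disc $\mathbb D$, with $|\nabla\sigma|\le M$. Let $Q=(2u_z)^2$, extended by $0$ on $\Sigma$, so that $|Q|=e^{2\sigma}a^{-2}$. Then
\[Q=e^s\,F\circ\chi,\]
where $\chi$ is a $P$-quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $1$, $F$ is holomorphic on $\chi(\mathbb D)$, and $s$ is H\"older, with exponent and norm controlled by $P$ and $M$.
\end{lemma}
\begin{proof}
Away from $\Sigma$ we have $Q=e^{2H}$, with $H=\sigma-\psi-i\theta$. Let the subscripts $1,2$ denote Euclidean derivatives in the directions $e^{i\theta}$ and $ie^{i\theta}$. Comparing \eqref{eq:omega} with $\omega=d\theta+{*d\sigma}$ gives $\theta_1=\sigma_2-\psi_2$ and $\theta_2=m\psi_1-\sigma_1$. Therefore
\[H_1+iH_2=(m-1)\psi_1,\qquad\operatorname{Re}(H_1-iH_2)=2\sigma_1-(m+1)\psi_1 .\]
With $k=(P-1)/(P+1)$ we get $|H_{\bar z}|\le k(|H_z|+M)$. So $Q_{\bar z}=\mu Q_z+cQ$ for measurable functions with $|\mu|\le k$ and $|c|\le2M$. Extend them by zero outside $\mathbb D$. By Ahlfors-Bers \cite{AB} there are a normalized quasiconformal map $\chi$ with Beltrami coefficient $\mu$, and a solution $s\in W^{1,2}_{\rm loc}$ of $s_{\bar z}=\mu s_z+c$ with the stated H\"older bound. The function $Qe^{-s}$ solves the Beltrami equation, so $F=(Qe^{-s})\circ\chi^{-1}$ is holomorphic off a finite set. It is continuous, hence holomorphic.
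\end{proof}

\subsection{The metric near a zero}
Let $g$ be $p$-adapted and let $x_0\in\Sigma$. Near $x_0$, normalize $u,v$ to vanish at $x_0$; they are then defined up to sign. Let $r$ be the $g$-distance from $x_0$. For $x\ne x_0$ put
\[\varrho_x(y)=\big(a(x)^2u(y)^2+b(x)^2v(y)^2\big)^{1/2}.\]
This is the distance from $x_0$ in the flat metric $g_x=a(x)^2du^2+b(x)^2dv^2$.

\begin{lemma}\label{lem:zero}
For $x$ close to $x_0$ we have $\varrho_x(x)\asymp r(x)$, and $a\asymp a(x)$ on the annulus
\[\mathcal A_x=\{y\mid \tfrac14\varrho_x(x)<\varrho_x(y)<4\varrho_x(x)\}.\]
The constants do not depend on $x$, and $\mathcal A_x$ shrinks to $x_0$ as $x\to x_0$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:qr} in a coordinate centered at $x_0$. Near $x_0$, the function $a^{-2}$ is comparable to a positive power of $|\chi|$. Since $\chi$ is quasisymmetric,
\begin{equation}\label{eq:mono}
a(x)\le Ca(y)\quad\text{and}\quad b(x)\le Cb(y)\qquad\text{whenever } r(y)\le2r(x).
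\end{equation}
So $g_x\le Cg$ along the $g$-geodesic from $x_0$ to $x$, which gives $\varrho_x(x)\le Cr(x)$. Also $g\le Cg_x$ on $\{r(x)/2\le r\le r(x)\}$. The flat segment from $x$ to $x_0$ crosses this annulus, so $r(x)\le C\varrho_x(x)$. As $\varrho_x(x)\to0$ and $a(x),b(x)\to\infty$, the annulus $\mathcal A_x$ shrinks to $x_0$.

Let $y\in\mathcal A_x$. If $r(y)\le r(x)$, then \eqref{eq:mono} gives
\[r(x)\asymp\varrho_x(y)\le C\varrho_y(y)\asymp r(y).\]
If $r(y)\ge r(x)$, it gives $r(y)\asymp\varrho_y(y)\le C\varrho_x(y)\asymp r(x)$. In both cases $r(y)\asymp r(x)$, and a bounded number of applications of \eqref{eq:mono} shows that $a(y)\asymp a(x)$.
\end{proof}

\subsection{Compactness}
In this subsection $g_j$ is a hyperbolic metric that is $\beta_j$-adapted to $\phi_j$, and $X_j\in\T(S)$ is its class.

\begin{lemma}\label{lem:bounded}
If $\phi_j\to\phi$ and $\beta_j(1)\asymp1$, then the $X_j$ lie in a compact subset of $\T(S)$.
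\end{lemma}
\begin{proof}
Choose representatives such that $\phi_j\to\phi$ smoothly away from $\Sigma$. Given $\gamma\in\Cv$, fix a compact annulus in $S\setminus\Sigma$ smoothly foliated by curves in $\gamma$. Averaging their lengths gives $\ell_{X_j}(\gamma)\le C_\gamma\int(a_j+b_j)\,du_j\,dv_j$. Considering $a_j\le1$ and $a_j\ge1$ separately, we find $a_j+b_j\le C(1+a_jb_j)$. So the integral is at most $C(\Area(\phi_j)+\Area(X_j))$. Thus every curve has bounded length along the sequence, which implies the claim.
\end{proof}

\begin{proposition}\label{prop:compact}
Suppose that $\beta_j\to\beta$, $X_j\to X$ and $\Area(\phi_j)\asymp1$. Choose representatives so that the $g_j$ are smooth metrics on $S$ converging smoothly to a metric $g$. Then a subsequence of $\phi_j$ converges in $\Q(S)$ to a flat structure $\phi$ to which $g$ is $\beta$-adapted, and the tensors $du_j^2$ converge uniformly to $du^2$.
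\end{proposition}
\begin{proof}
\emph{Step 1: the forms converge.}
Cover $S$ by finitely many isothermal charts for $g_j$ that converge smoothly. Let $M_j=\max|du_j|$. By Lemma \ref{lem:qr}, compactness of normalized quasiconformal maps and Montel's theorem, a subsequence of $Q_j/M_j^2$ converges locally uniformly in each chart, with local H\"older bounds, to a function of the form $e^sF\circ\chi$. Such a function vanishes identically or has isolated zeros. The limit is non-zero somewhere and $S$ is connected, so its zero set $\Sigma$ is finite.

The area $\int(a_j\beta_j(a_j))^{-1}\dvol$ of $\phi_j$ would tend to $\infty$ if $M_j\to\infty$, and to $0$ if $M_j\to0$. So we may assume that $Q_j$ itself converges. On compact subsets of $S\setminus\Sigma$, the forms $du_j$ are eventually bounded away from zero and bounded in H\"older norm. They solve $d((a_j/b_j)\,{*du_j})=0$, with $a_j=1/|du_j|$. This quasilinear equation is elliptic, with eigenvalue ratio $m\in[1,P]$. By Schauder estimates, $\pm(du_j,dv_j)$ converges smoothly on $S\setminus\Sigma$ to a pair of closed forms $\pm(du,dv)$. Moreover $g=a^2du^2+\beta(a)^2dv^2$, and $a\to\infty$ at $\Sigma$.

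\emph{Step 2: the limit is a flat structure.}
Let $x_0\in\Sigma$ correspond to a zero of $F$ of order $n-2\ge1$. On the double cover of a disc branched at $x_0$, the closed form $du+i\,dv$ is single-valued. It is bounded for $g$, so it has a continuous primitive $w$ with $w(x_0)=0$. Away from $x_0$, the map $w$ is an orientation-preserving local diffeomorphism, so its fibers are countable.

The map $w$ is also open at $x_0$. Indeed, there are arbitrarily small circles around $x_0$ on which $w\ne0$. The winding number of $w$ on such a circle counts the preimages, inside it, of any small non-zero value. Some such value is attained, so all are. By Sto\"ilow's theorem $w$ is topologically a power map. Hence $x_0$ is a cone point of $|dw|^2$. The horizontal line field has index $1-n/2$, so the angle is $n\pi$. Thus $dw^2$ defines a flat structure $\phi$ with zero set $\Sigma$.

\emph{Step 3: $\phi_j\to\phi$.}
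We check (F1) for $|du|$; the case of $|dv|$ is the same. Integrating along fixed curves in $S\setminus\Sigma$ gives $\limsup i(\gamma,|du_j|)\le i(\gamma,|du|)$. It also shows that the $\phi_j$-geodesics $c_j\in\gamma$ have bounded $\phi_j$-length.

Consider the $g$-discs of small radius $\epsilon$ around $\Sigma$. For large $j$, distinct lifts of these discs to the universal cover are at $\phi_j$-distance bounded below independently of $\epsilon$. So a lift of one period of $c_j$ meets at most $N$ of them, with $N$ independent of $\epsilon$ and $j$. For each in turn, replace the part between the first entry and the last exit by two radii. The new arcs have total $\phi$-length at most $CN\epsilon$. The rest of $c_j$ lies outside the discs, where $|du|\le|du_j|+o(1)|dw_j|$. By (F2),
\[i(\gamma,|du|)\le i(\gamma,|du_j|)+o(1)+CN\epsilon .\]
Let $j\to\infty$ and then $\epsilon\to0$.
\end{proof}

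\section{A Schwarz lemma for adapted metrics}\label{sec:schwarz}

We now compare two metrics adapted to the same flat structure. We have no a priori bound on their ratio near $\Sigma$, so we use an integral argument in place of the maximum principle.

\begin{proposition}\label{prop:schwarz}
For $i=1,2$, let $g_i=a_i^2du^2+a_i^{2(p-1)}dv^2$ be $p$-adapted to $\phi$, with curvature $-\kappa_i$. If $\kappa_1\le\kappa_2$, then $a_2\le a_1$. If $\kappa_1<\kappa_2$, then $a_2<a_1$ on $S\setminus\Sigma$.
\end{proposition}
\begin{proof}
\emph{Step 1: a positive measure.}
Put
\[\delta=\psi_2-\psi_1,\qquad U=A(\psi_2)-A(\psi_1),\qquad V=B(\psi_2)-B(\psi_1),\]
where now $\psi_i=\log a_i$. Then $U=\alpha\delta$ and $V=\hat\alpha\delta$ for smooth positive functions $\alpha,\hat\alpha$ on $S\setminus\Sigma$. Let $\mathcal L\xi=(\alpha\xi)_{uu}+(\hat\alpha\xi)_{vv}$. By \eqref{eq:curv},
\[\mathcal L\delta=U_{uu}+V_{vv}=W:=\kappa_2a_2^p-\kappa_1a_1^p .\]
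The function $W$ is integrable for $du\,dv$, and it is positive on $\Omega=\{\delta>0\}$. If $\zeta$ is smooth and convex, then
\[\mathcal L(\zeta(\delta))\ge\zeta'(\delta)W+(\alpha_{uu}+\hat\alpha_{vv})\big(\zeta(\delta)-\delta\zeta'(\delta)\big).\]
Let $\zeta(x)$ tend to $x^+=\max(x,0)$, with $\zeta=0$ on $\R_{\le0}$. We obtain Kato's inequality: the distribution $T=\mathcal L(\delta^+)\,du\,dv$ is a measure on $S\setminus\Sigma$, and
\[T\ge\mathbf 1_\Omega W\,du\,dv\ge0 .\]
We will show that $T=0$, which gives $\Omega=\emptyset$.

\emph{Step 2: cutoff functions.}
We choose smooth functions $0\le\eta_j\le1$ that vanish near $\Sigma$ and equal $1$ outside neighborhoods shrinking to $\Sigma$. Then
\begin{equation}\label{eq:test}
\int\eta_j\,dT=\sum_{x_0\in\Sigma}I_j(x_0),\qquad I_j(x_0)=\int_D\big(U^+(\eta_j)_{uu}+V^+(\eta_j)_{vv}\big)\,du\,dv,
\end{equation}
where $D$ is a fixed small disc around $x_0$. There are three cases at $x_0$. In the first two, any choice of $\eta_j$ works.

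(a) If $\delta<0$ on a punctured neighborhood of $x_0$, then $I_j(x_0)=0$ for large $j$.

(b) Suppose $\delta>0$ on a punctured neighborhood, which we may assume contains $\overline D\setminus\{x_0\}$. By \eqref{eq:GB}, $\int_{\partial D}(\omega_2-\omega_1)=\int_DW\,du\,dv$. Integrating by parts and using \eqref{eq:omega},
\[I_j(x_0)=\int_D\eta_jW\,du\,dv-\int_{\partial D}(\omega_2-\omega_1)=\int_D(\eta_j-1)W\,du\,dv\longrightarrow0 .\]

(c) Otherwise there are points $x_j\to x_0$ with $\delta(x_j)=0$. Then $g_1$ and $g_2$ define the same function $\varrho_{x_j}$ and the same annulus $\mathcal A_{x_j}$. Put $c_j=a_1(x_j)=a_2(x_j)$ and $r_j=\varrho_{x_j}(x_j)$, so that $r_j\to0$. We rescale:
\[\tilde w=\tilde u+i\tilde v=(c_ju+ic_j^{p-1}v)/r_j,\qquad\tilde\psi_i=\psi_i-\log c_j .\]
This identifies $\mathcal A_{x_j}$ with the fixed annulus $\mathcal A=\{1/4<|\tilde w|<4\}$ of a flat cone, and $x_j$ lies on $|\tilde w|=1$. The functions $\tilde\psi_i$ solve \eqref{eq:curv} in the new coordinates, with $\kappa_i$ replaced by $\kappa_ir_j^2$. By Lemma \ref{lem:zero} they are bounded on $\mathcal A$ independently of $j$. So the equation is uniformly elliptic and in divergence form, and the De Giorgi-Nash and Schauder estimates bound all derivatives of $\tilde\psi_i$ on compact subsets of $\mathcal A$.

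By \eqref{eq:AB}, the rescaling multiplies $U$ by $c_j^{2-p}$ and $V$ by $c_j^{p-2}$. It follows that the measure $T$ and the integral $I_j(x_0)$ are given by the same formulas in the rescaled quantities. Near $x_0$ we take $\eta_j=\eta(|\tilde w|)$, for a fixed function $\eta$ equal to $0$ on $[0,1/2]$ and to $1$ on $[2,\infty)$. Then $I_j(x_0)$ is bounded.

\emph{Step 3: the measure vanishes.}
In all three cases $I_j(x_0)$ is bounded. By \eqref{eq:test} and Fatou's lemma, $T$ has finite total mass. In case (c) the annuli shrink to $x_0$, so $T(\mathcal A_{x_j})\to0$.

Pass to a subsequence along which $\tilde\psi_1,\tilde\psi_2$ converge smoothly on $\mathcal A$ and $x_j$ converges to $x_\infty\in\mathcal A$. Denote the limits of the rescaled $\delta$ and $\mathcal L$ by $\delta_\infty$ and $\mathcal L_\infty$. Then $\mathcal L_\infty(\delta_\infty^+)=0$ in the sense of distributions. The operator $\mathcal L_\infty$ is elliptic with smooth coefficients, so $\delta_\infty^+$ is smooth. It is non-negative and vanishes at $x_\infty$. By the strong maximum principle, which in this situation needs no sign condition on the zeroth order term, $\delta^+_\infty=0$ on $\mathcal A$. Hence $I_j(x_0)\to0$ in case (c) too.

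Since $\Sigma$ is finite, we can use one subsequence for all zeros. Now \eqref{eq:test} and Fatou's lemma give $T=0$. This proves $a_2\le a_1$.

\emph{Step 4: strict inequality.}
If $\delta(x)=0$ for some $x\notin\Sigma$, then $U$ and $V$ have a maximum at $x$. So $(\kappa_2-\kappa_1)a_1(x)^p=W(x)\le0$, which is impossible if $\kappa_1<\kappa_2$.
\end{proof}

\section{Stretch lines}\label{sec:stretch}

In this section we construct the adapted metrics and prove Theorem \ref{thm:stretch}.

\subsection{Existence of adapted metrics}
For $p=2$ the adapted hyperbolic metric is given by the uniformization theorem, and $\pi_2:\Q(S)\to\T(S)$ is the usual projection.

\begin{proposition}\label{prop:unif}
Every $\phi\in\Q(S)$ has a unique $p$-adapted hyperbolic metric. Its class $\pi_p(\phi)$ depends continuously on $(p,\phi)\in[2,\infty)\times\Q(S)$, and $\pi_p:\Q^1(S)\to\T(S)$ is proper.
\end{proposition}
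\begin{proof}
Uniqueness follows from Proposition \ref{prop:schwarz}. For existence, we first treat a profile with $\beta(a)=ca$ for all large $a$. Consider the profiles $\beta_\tau(a)=(ca)^{1-\tau}\beta(a)^\tau$, for $0\le\tau\le1$. Let $I$ be the set of $\tau$ such that $\phi$ has a $\beta_\tau$-adapted hyperbolic metric. It is closed by Lemma \ref{lem:bounded} and Proposition \ref{prop:compact}. Let $R$ be the closed Riemann surface with coordinates $u+icv$. Its hyperbolic metric $g_0=e^{2\psi_0}(du^2+c^2dv^2)$ shows that $0\in I$.

We prove that $I$ is open. For $\xi\in C^{2,1/2}(R)$ put $\psi=\psi_0+\xi$, $a=e^\psi$ and $b=\beta_\tau(a)$. The metric $a^2du^2+b^2dv^2$ equals $e^{2\xi}g_0$ near $\Sigma$. Conversely, a $\beta_\tau$-adapted metric is conformal to $g_0$ near $\Sigma$, so by removal of singularities it has this form with $\xi$ smooth on $R$. The curvature equation is
\[\mathcal N(\tau,\xi):=e^{-2\psi_0}\big(A(\psi)_{uu}+B(\psi)_{vv}-ab\big)=0 ,\]
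where $A,B$ are associated with $\beta_\tau$. Near $\Sigma$ we have $\mathcal N=c(\Delta_{g_0}\xi+1-e^{2\xi})$. So $\mathcal N$ is an elliptic operator on all of $R$, and is a smooth map to $C^{0,1/2}(R)$. At a solution, its linearization in $\xi$ and the adjoint of the linearization for the area of $g_0$ are
\begin{align*}
L\eta&=e^{-2\psi_0}\big((A'\eta)_{uu}+(B'\eta)_{vv}-(1+m)ab\,\eta\big),\\
L^*\eta&=e^{-2\psi_0}\big(A'\eta_{uu}+B'\eta_{vv}-(1+m)ab\,\eta\big).
\end{align*}
Near $\Sigma$ both equal $c(\Delta_{g_0}\eta-2e^{2\xi}\eta)$. The zeroth order coefficient of $L^*$ is negative, so $L^*$ is injective by the maximum principle. As $L$ has index zero, it is invertible. By the implicit function theorem and elliptic regularity, $I$ is open. Hence $1\in I$.

Now choose profiles $\beta_j$ with $P=p-1$, equal to $a^{p-1}$ for $a\le j$ and to a multiple of $a$ for large $a$. Lemma \ref{lem:bounded} and Proposition \ref{prop:compact}, applied with $\phi_j=\phi$, give a $p$-adapted hyperbolic metric. The same two results, together with uniqueness, give continuity. Properness follows from Proposition \ref{prop:compact}.
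\end{proof}

\subsection{The length-area inequality}
In the next two lemmas $\phi\in\Q^1(S)$, and $X=(S,g)$ is its $p$-adapted hyperbolic metric. Since $|du|$ and $|dv|$ are bounded, the identity from $X$ to the flat metric of $\phi$ is Lipschitz.

\begin{lemma}\label{lem:area}
Let $h$ be a homeomorphism of $S$ homotopic to the identity, which is Lipschitz from $X$ to the flat metric of $\phi$. Then $\|h^*du\|_{L^p(X)}\ge1$. If equality holds, then $h^*du=\pm du$ almost everywhere.
\end{lemma}
\begin{proof}
A lift of $h$ to the universal cover moves points a bounded flat distance. So by (F2) there is a constant $C$ such that $\int_I|(u\circ h)_u|\,|du|\ge l-C$ for every horizontal segment $I$ of length $l$ avoiding $\Sigma\cup h^{-1}(\Sigma)$. We average over all such segments, using that the horizontal flow preserves area on the orientation double cover. Dividing by $l$ and letting $l\to\infty$ gives the first inequality in
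\[1\le\int|(u\circ h)_u|\,du\,dv\le\int a|h^*du|\,du\,dv\le\Big(\int a^p|h^*du|^p\,du\,dv\Big)^{1/p}.\]
The last term is $\|h^*du\|_{L^p(X)}$. Equality forces $|(u\circ h)_u|=a|h^*du|=1$ almost everywhere, and hence $(u\circ h)_v=0$.
\end{proof}

\begin{lemma}\label{lem:cylinder}
If $\phi$ is a single horizontal cylinder with core $\gamma$ and circumference $c$, then $\ell_{p,X}(\gamma)=c$.
\end{lemma}
\begin{proof}
The function $\rho=|du|$ has norm $1$, and $L_\rho(\gamma)\ge c$ by (F2). For any $\rho$, integrating over the closed leaves, which have total height $1/c$, gives
\[L_\rho(\gamma)/c\le\int\rho\,a\,du\,dv\le\|\rho\|_{L^p(X)}.\qedhere\]
\end{proof}

\subsection{Stretch maps}
\begin{proof}[Proof of Theorem \ref{thm:stretch}]
The first assertion is part of Proposition \ref{prop:unif}. Let $u_t=e^tu$ and $v_t=e^{-t}v$, and write the metrics of $X=X^0_\phi$ and $Y=X^t_\phi$ as
\[g_X=a^2du^2+a^{2(p-1)}dv^2,\qquad g_Y=\tilde a^2du_t^2+\tilde a^{2(p-1)}dv_t^2 .\]
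The horizontal and vertical directions are orthogonal for both metrics. The identity stretches them by
\[s_1=e^t\,\tilde a/a,\qquad s_2=e^{-t}(\tilde a/a)^{p-1}=e^{-pt}s_1^{p-1}.\]
Let $L=e^{pt/(p-2)}>1$. Since $L^{p-2}=e^{pt}$, we have
\[L^2g_X=(Le^{-t}a)^2du_t^2+(Le^{-t}a)^{2(p-1)}dv_t^2 .\]
So $L^2g_X$ is $p$-adapted to $\phi_t$, with curvature $-L^{-2}$. Proposition \ref{prop:schwarz} gives $\tilde a<Le^{-t}a$, that is, $s_1<L$. Hence
\[s_2/s_1=(s_1/L)^{p-2}<1 .\]
Therefore $|D\Phi^t|=s_1<L$ and $|D\Phi^t|^p/J_{\Phi^t}=s_1^{p-1}/s_2=e^{pt}$ away from the finite set $\Sigma$. This proves (1) and (2).

For (3), let $f\in\mathcal H(X,Y)$ have $K_p(f)\le e^{pt}$. By Lemma \ref{lem:area}, and by \eqref{eq:pullback} with $\rho=|du_t|_{g_Y}$,
\[e^{pt}\le\int_X|f^*du_t|^p\dvol\le\int_X(\rho\circ f)^p|Df|^p\dvol\le e^{pt}\int_Y\rho^p\dvol=e^{pt}.\]
So equality holds throughout, and almost everywhere
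\[f^*du=\pm du,\qquad|f^*du_t|=(\rho\circ f)|Df|,\qquad|Df|^p=e^{pt}J_f .\]
The second identity says that $du_t$ is a covector of maximal stretch for $f^*$. So $f^*$ preserves its orthogonality to $dv_t$, and $f^*dv$ is a multiple of $dv$. Moreover
\[f^*(du\wedge dv)=(\rho\circ f)^pJ_f\dvol=e^{-pt}|f^*du_t|^p\dvol=du\wedge dv .\]
Thus $Df=\pm\mathrm{Id}$ almost everywhere in the natural coordinates of $\phi$. In these coordinates $f$ is locally Lipschitz off a finite set, so it is a holomorphic automorphism of the Riemann surface underlying $\phi$. Being homotopic to the identity, it is the identity. This proves (3), and also $d_p(X,Y)=t$.

If $\phi$ is a single horizontal cylinder with core $\gamma$, then Lemma \ref{lem:cylinder} gives $\ell_{p,Y}(\gamma)=e^t\ell_{p,X}(\gamma)$. Since $D_p\le d_p$, we get $D_p(X,Y)=t$. The general case of (4) follows from (F3) and the continuity of $\pi_p$ and $D_p$.
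\end{proof}

\section{The geometry of the distance \texorpdfstring{$d_p$}{dp}}\label{sec:geometry}

We now derive the remaining results of the introduction. Given a metric representing $\pi_p(\phi)$, we always choose the representative of $\phi$ to which that metric is adapted. It is unique, because an isometry homotopic to the identity is the identity.

\subsection{Any two points lie on a stretch line}

\begin{lemma}\label{lem:direction}
Let $\phi,\phi'\in\Q^1(S)$ have the same $p$-adapted metric, and the same horizontal direction outside a finite set. Then $\phi=\phi'$.
\end{lemma}
\begin{proof}
Locally $du'=c\,du$ with $c>0$, and so $dv'=c^{p-1}dv$. Both forms are closed, hence $c_v=c_u=0$. Thus $c$ is constant, and comparing areas gives $c^p=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\Lambda(\phi,t)=(X^0_\phi,X^t_\phi)$. This map is continuous, and it avoids the diagonal by Theorem \ref{thm:stretch}(4).

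Suppose $\Lambda(\phi,t)=\Lambda(\phi',t')$. Then $t=t'$ by Theorem \ref{thm:stretch}(4). The two $p$-stretch maps coincide by (3), so $\phi$ and $\phi'$ have the same horizontal direction by (1). By Lemma \ref{lem:direction}, $\phi=\phi'$. So $\Lambda$ is injective. Its source and target are manifolds of dimension $2\dim\T(S)$, so it is open by invariance of domain.

Suppose $\Lambda(\phi_j,t_j)\to(X,Y)$ with $X\ne Y$. Then $t_j\to t=d_p(X,Y)$, and a subsequence of $\phi_j$ converges to some $\phi$ because $\pi_p$ is proper. By continuity $X=X^0_\phi$ and $Y=X^t_\phi$, which forces $t>0$. So the image of $\Lambda$ is also closed. The complement of the diagonal is connected, hence $\Lambda$ is a homeomorphism. The other assertions follow from Theorem \ref{thm:stretch}.
\end{proof}

\subsection{Geodesics and the Finsler metric}
By a \emph{Finsler metric} we mean a continuous function on the tangent bundle that is convex, positively homogeneous and positive away from $0$ on each tangent space.

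\begin{proof}[Proof of Corollary \ref{cor:geodesic}]
By Theorem \ref{thm:main}, $d_p=D_p$ is positive off the diagonal, and any $X\ne Y$ are joined by a unique $p$-stretch line. Let $f$ be the $p$-stretch map from $X$ to $Y$. Suppose that $Z\ne X,Y$ satisfies $d_p(X,Z)+d_p(Z,Y)=d_p(X,Y)$, and let $f_1:X\to Z$ and $f_2:Z\to Y$ be the $p$-stretch maps. By Lemma \ref{lem:basic} and unique extremality, $f=f_2\circ f_1$. By Theorem \ref{thm:stretch}(1), $|Df|=(|Df_2|\circ f_1)|Df_1|$ outside a finite set. Hence $f$ and $f_1$ have the same direction of maximal stretch. By Lemma \ref{lem:direction}, $Z$ lies on the $p$-stretch segment from $X$ to $Y$. So this segment is the only geodesic.

For the Finsler metric we work in a chart of $\T(S)$, over which we choose a smooth family of metrics $g_X$. Let $\phi\in\Q^1(S)$ and $X=\pi_p(\phi)$. For a tangent vector $\xi$ at $X$, with associated variation $\dot g$ of the metric, put
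\[\alpha_\phi(\xi)=\int_X\Big(\frac12|du|^{p-2}\,\dot g(\nabla u,\nabla u)-\frac1{2p}|du|^p\operatorname{tr}\dot g\Big)\dvol .\]
By Proposition \ref{prop:compact}, the linear form $\alpha_\phi$ depends continuously on $\phi$. Taylor expansion gives, locally uniformly,
\begin{equation}\label{eq:taylor}
\log\|du\|_{L^p(g_Y)}=-\alpha_\phi(Y-X)+O(|Y-X|^2).
\end{equation}
Define $N_X(\xi)=\max\{\alpha_\phi(\xi)\mid\pi_p(\phi)=X\}$. It is convex and positively homogeneous in $\xi$. It is continuous because $\pi_p:\Q^1(S)\to\T(S)$ is proper, and is open and onto by Theorem \ref{thm:main}.

Let $f:X\to Y$ be the $p$-stretch map and $t=d_p(X,Y)$. For every $\phi$ over $X$, Lemma \ref{lem:area} and \eqref{eq:pullback} give
\[1\le\|f^*du\|_{L^p(g_X)}\le e^t\|du\|_{L^p(g_Y)}.\]
Now let $\phi$ be the flat structure of $f$, and let $\phi'$ be the representative of $\phi_t$ to which $g_Y$ is adapted. The map $h=f^{-1}$ satisfies $h^*(du,dv)=\pm(e^{-t}du',e^tdv')$. These forms are bounded, so Lemma \ref{lem:area} applies to $h$ and gives $e^t\le\|du'\|_{L^p(g_X)}$. Using \eqref{eq:taylor} in both inequalities,
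\[N_X(Y-X)-O(|Y-X|^2)\le d_p(X,Y)\le N_Y(Y-X)+O(|Y-X|^2).\]
So $d_p(X,Y)=N_X(Y-X)+o(|Y-X|)$, locally uniformly. In particular $N$ does not depend on our choices. It is positive on non-zero vectors by \eqref{eq:lip}, since $d_{Th}$ is induced by a Finsler metric \cite{Th}.

It follows that $d_p$-geodesics are locally Lipschitz, and that the $d_p$-length of any Lipschitz path $c$ is $\int N(\dot c)$. As $d_p$ is geodesic, it is the distance induced by $N$.
\end{proof}

\subsection{The limits \texorpdfstring{$p\to2$ and $p\to\infty$}{in p}}

\begin{proof}[Proof of Theorem \ref{thm:limits}]
(1) Let $X\ne Y$ and $p_j\to p$ in $[2,\infty)$. Write $X=\pi_{p_j}(\phi_j)$ and $Y=\pi_{p_j}((\phi_j)_{t_j})$, with $t_j=d_{p_j}(X,Y)$. Comparison with a fixed diffeomorphism shows that $t_j$ is bounded. By Proposition \ref{prop:compact}, every subsequence has a further subsequence with $(\phi_j,t_j)\to(\phi,t)$. By Proposition \ref{prop:unif}, $X=\pi_p(\phi)$ and $Y=\pi_p(\phi_t)$. So $t=d_p(X,Y)$, by Theorem \ref{thm:stretch} if $p>2$ and by Teichm\"uller's theorem if $p=2$.

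(2) By Lemma \ref{lem:length}, $D_p\to d_{Th}$ locally uniformly. Since $d_p=D_p$, letting $p\to\infty$ in \eqref{eq:lip} gives $d_{Lh}=d_{Th}$.

(3) By Lemma \ref{lem:bounded}, for $t$ in a compact interval the points $\pi_p(\phi_t)$ lie in a compact set independent of $p$. By (2), on this interval
\[d_{Th}(\pi_p(\phi_s),\pi_p(\phi_t))\longrightarrow t-s\qquad\text{uniformly for } s\le t .\]
The Arzel\`a-Ascoli argument gives a subsequence converging locally uniformly to a geodesic $X^t$ of $d_{Th}$.

Let $\lambda(\phi')$ be the horizontal measured lamination of $\phi'\in\Q^1(S)$, and let $X'=\pi_p(\phi')$. If $\phi'$ is a single cylinder with core $\gamma$ and circumference $c$, then $\lambda(\phi')=\gamma/c$. By Lemma \ref{lem:cylinder},
\[1/\ell_{X'}(\lambda(\phi'))=\ell_{p,X'}(\gamma)/\ell_{X'}(\gamma).\]
So the left-hand side satisfies the bounds of Lemma \ref{lem:length}. By (F3) and continuity, it does so for every $\phi'$. Taking $\phi'=\phi_t$ and letting $p\to\infty$, we get $\ell_{X^t}(e^{-t}\lambda)=1$. Thus $\lambda$ maximizes the length ratio from $X^s$ to $X^t$ for all $s<t$. If its support is maximal, this implies that $X^t$ lies on the stretch line from $X^s$ directed by $\lambda$ \cite[\S8]{Th}.
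\end{proof}

\subsection{Surfaces with boundary}
Let $S'$ be as in Corollary \ref{cor:boundary}, and let $S$ be its double. Hyperbolic structures on $S'$ have geodesic boundary, of arbitrary length. Doubling $X\mapsto X^d$ identifies $\T(S')$ with the submanifold of $\T(S)$ fixed by the reflection. The arc distance $d_A$ is defined like $d_{Th}$, using essential arcs as well as closed curves. It satisfies $d_A(X,Y)=d_{Th}(X^d,Y^d)$ by \cite[Corollary 2.8]{LPST}.

\begin{proof}[Proof of Corollary \ref{cor:boundary}]
Let $f:X^d\to Y^d$ be the $p$-stretch map, and let $\iota_X,\iota_Y$ be the reflections. The map $\iota_Y\circ f\circ\iota_X$ is homotopic to $f$ and has the same $p$-distortion, so it equals $f$. Hence $f$ maps the fixed set $\partial X$ onto $\partial Y$. Being homotopic to the identity, $f$ preserves each oriented boundary curve, and therefore each half of the double. Its restriction $X\to Y$ is homotopic to the identity, as we see by composing a homotopy with the folding map $Y^d\to Y$.

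Conversely, every element of $\mathcal H(X,Y)$ doubles to an element of $\mathcal H(X^d,Y^d)$ with the same $p$-distortion. So $f|_X$ is the unique minimizer, and $d_p(X,Y)=d_p(X^d,Y^d)$.

The reflection acts isometrically on $(\T(S),d_p)$. It therefore fixes the unique geodesic from $X^d$ to $Y^d$, which must lie in $\T(S')$. Hence $\T(S')$ is uniquely geodesic, and its distance is induced by the restriction of the Finsler metric. Finally, $d_p(X,Y)\to d_{Th}(X^d,Y^d)=d_A(X,Y)$ by Theorem \ref{thm:limits}. Since $d_A\le d_{Lh}\le\frac p{p-2}d_p$ on $\T(S')$, this also gives $d_A=d_{Lh}$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ah} L.~V. Ahlfors, \emph{An extension of Schwarz's lemma}, Trans. Amer. Math. Soc. \textbf{43} (1938), 359--364.

\bibitem{AB} L.~V. Ahlfors and L.~Bers, \emph{Riemann's mapping theorem for variable metrics}, Ann. of Math. \textbf{72} (1960), 385--404.

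\bibitem{AD} D.~Alessandrini and V.~Disarlo, \emph{Generalized stretch lines for surfaces with boundary}, arXiv:1911.10431.

\bibitem{AS} G.~Alessandrini and M.~Sigalotti, \emph{Geometric properties of solutions to the anisotropic $p$-Laplace equation in dimension two}, Ann. Acad. Sci. Fenn. Math. \textbf{26} (2001), 249--266.

\bibitem{AL} G.~Aronsson and P.~Lindqvist, \emph{On $p$-harmonic functions in the plane and their stream functions}, J. Differential Equations \textbf{74} (1988), 157--178.

\bibitem{AIM} K.~Astala, T.~Iwaniec and G.~Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton Univ. Press, 2009.

\bibitem{Bers} L.~Bers, \emph{Quasiconformal mappings and Teichm\"uller's theorem}, Analytic functions, Princeton Univ. Press, 1960, 89--119.

\bibitem{BI} B.~Bojarski and T.~Iwaniec, \emph{$p$-harmonic equation and quasiregular mappings}, Banach Center Publ. \textbf{19} (1987), 25--38.

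\bibitem{DU1} G.~Daskalopoulos and K.~Uhlenbeck, \emph{Transverse measures and best Lipschitz and least gradient maps}, arXiv:2010.06551.

\bibitem{DU2} G.~Daskalopoulos and K.~Uhlenbeck, \emph{Analytic properties of stretch maps and geodesic laminations}, arXiv:2205.08250.

\bibitem{Fu} B.~Fuglede, \emph{Extremal length and functional completion}, Acta Math. \textbf{98} (1957), 171--219.

\bibitem{GM} F.~P. Gardiner and H.~Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. \textbf{16} (1991), 209--237.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{GGR} V.~Gol'dshtein, L.~Gurov and A.~Romanov, \emph{Homeomorphisms that induce monomorphisms of Sobolev spaces}, Israel J. Math. \textbf{91} (1995), 31--60.

\bibitem{Ke} S.~P. Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology \textbf{19} (1980), 23--41.

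\bibitem{LPST} L.~Liu, A.~Papadopoulos, W.~Su and G.~Th\'eret, \emph{On length spectrum metrics and weak metrics on Teichm\"uller spaces of surfaces with boundary}, Ann. Acad. Sci. Fenn. Math. \textbf{35} (2010), 255--274.

\bibitem{MY} G.~Martin and C.~Yao, \emph{$L^p$-extremal Teichm\"uller mappings between Riemann surfaces are diffeomorphisms}, arXiv:2607.04051.

\bibitem{Ma} H.~Masur, \emph{The Jenkins-Strebel differentials with one cylinder are dense}, Comment. Math. Helv. \textbf{54} (1979), 179--184.

\bibitem{PW} H.~Pan and M.~Wolf, \emph{Ray structures on Teichm\"uller space}, arXiv:2206.01371.

\bibitem{St} K.~Strebel, \emph{Quadratic differentials}, Springer, 1984.

\bibitem{DT} D.~P. Thurston, \emph{Elastic graphs}, arXiv:1607.00340.

\bibitem{Th} W.~P. Thurston, \emph{Minimal stretch maps between hyperbolic surfaces}, 1986 preprint, arXiv:math/9801039.

\end{thebibliography}

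\end{document}
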